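\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\operatorname{Re}}
\newcommand{\I}{\operatorname{Im}}

\begin{document}

\title{Spectral instability of Poiseuille flow\\ in multiply connected pipes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that laminar flow along a straight pipe is linearly unstable at every
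sufficiently large Reynolds number $R$ as soon as the smooth cross-section has a
hole. No symmetry is required, and the size, shape and position of the hole are
arbitrary. Eccentric annuli, rod bundles and a circular pipe containing a thin
wire are all covered. The growing modes have wavenumber of order $R^{-1/7}$ and
growth rate at least of order $R^{-3/7}$. Following Grenier, Guo and Nguyen, we
separate the linearized operator into a Rayleigh part and an Airy part, here for
a system of partial differential equations on the cross-section. We do this at
complex wavenumbers, for which there is no critical layer. A minimum principle
then carries the instability to real wavenumbers.
\end{abstract}

\tableofcontents

\section{Introduction}

Whether laminar flow in a pipe is stable is among the oldest questions of fluid
mechanics, and the answer depends on the shape of the pipe. Between two parallel
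plates, viscosity makes the flow linearly unstable at high Reynolds number. In a
circular pipe it does not. For other cross-sections, what is known comes
essentially from computations and formal expansions. We settle the question here
for every smooth cross-section that is not simply connected.

Let $D$ be a bounded connected open set with smooth boundary, either in $\RR^2$
or in the flat cylinder $\RR\times\mathbb T$. The second case describes a channel
with periodic longitudinal grooves. Denote by $x\in D$ the transverse variable
and by $z\in\RR$ the axial one. Poiseuille flow is the steady solution $U(x)e_z$
of the Navier--Stokes equations given by
\begin{equation}\label{Pois}
-\Delta U=1\quad\mbox{in }D,\qquad U=0\quad\mbox{on }\D D .
\end{equation}
A perturbation $u=(v,w)$, with transverse part $v$ and axial part $w$, obeys at
the linear level
\begin{equation}\label{LNS}
u_t+U\D_zu+(v\cdot\nabla U)e_z+\nabla P=\frac1R\Delta u,\qquad
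\nabla\cdot u=0,\qquad u_{|\D D\times\RR}=0 .
\end{equation}
The flow is spectrally unstable if \eqref{LNS} has a nonzero solution
proportional to $e^{\lambda t-i\alpha z}$ with $\alpha$ real and $\R\lambda>0$.

\bigskip
{\bf Plane flows.} The viscous instability of plane Poiseuille flow and of
boundary layers was found by Heisenberg, Tollmien and Lin; see \cite{DR}.
Grenier, Guo and Nguyen \cite{GGN,GGNc} proved it by inverting the Rayleigh and
Airy operators separately and combining a slow inviscid mode with a fast viscous
one. More recently, the neighborhood of the neutral curve was analyzed in
\cite{CWuZ} for boundary layers and in \cite{LWZ} for plane Poiseuille flow. In
all of these works the base flow depends on one variable, and the spectral
problem is an ordinary differential equation.

\bigskip
{\bf Pipes.} For bounded plane cross-sections the picture is as follows.
\begin{itemize}
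\item The circular pipe is believed to be stable for all $R$. Chen, Wei and Zhang
\cite{CWZ} proved this for large $R$.
\item For rectangles and ellipses, computations show instability above a critical
aspect ratio \cite{TY,KD}. Smith \cite{Smith} developed a formal high Reynolds
number theory for general cross-sections.
\item For the concentric annulus, instability was found numerically by Mott and
Joseph \cite{MJ} and studied in detail by Heaton \cite{Heaton}. Inviscid criteria
for axisymmetric profiles are given in \cite{DMS}. Computations for eccentric
annuli can be found in \cite{MWNT}.
\end{itemize}
Apart from very narrow annuli at a fixed $R$, which are perturbations of the
channel, we know of no pipe for which instability has been proved. Nor do we know
of an earlier prediction, even a formal one, that a hole always suffices.

\begin{theorem}\label{theo-main}
Assume that $\D D$ has at least two connected components. Let
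$U\in C^\infty(\overline D)$ satisfy
\begin{equation}\label{hypU}
U>0\quad\mbox{in }D,\qquad U=0\quad\mbox{and}\quad\nabla U\ne0\quad\mbox{on }\D D .
\end{equation}
There are positive constants $R_c,c_0,C_0$, depending only on $D$ and $U$, such
that for every $R\ge R_c$ the system \eqref{LNS} has a smooth nonzero solution
$u=\hat u(x)e^{\lambda t-i\alpha z}$ with
$$
c_0R^{-1/7}\le\alpha\le C_0R^{-1/7},\qquad \R\lambda\ge c_0R^{-3/7}.
$$
In particular, Poiseuille flow \eqref{Pois} is spectrally unstable for all
$R\ge R_c$.
\end{theorem}

The solution of \eqref{Pois} satisfies \eqref{hypU} by the maximum principle and
Hopf's lemma. Thus a wire of any positive radius, placed anywhere in a circular
pipe and parallel to its axis, destabilizes the flow. Likewise, no smooth
longitudinal grooving of the walls of a channel removes its instability. The
example of the disc shows that the hypothesis on $\D D$ cannot be dropped. The
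theorem makes no assumption on inviscid stability. For fixed $R$, nonlinear
instability in the pipe of period $2\pi/\alpha$ follows from the usual
linearization principle \cite{Yud}.

The theorem says nothing about simply connected pipes. Moreover, the last step of
the proof is indirect. It produces an unstable wavenumber in the stated range,
but it does not locate the neutral curve or identify the eigenvalue with a given
branch.

The splitting into a Rayleigh and an Airy part, and the slow and fast modes of
Section \ref{sec-Airy}, are adapted from \cite{GGN,GGNc}. Our energy estimate uses
the multiplier of Howard's semicircle theorem \cite{Howard}; see \cite{Hocking}
for non-planar flows. Wall layers with transversally varying shear occur in the
formal theories \cite{Smith,HS}. The reduction to a matrix is a Grushin problem
\cite{SZ}, and the minimum principle is a variant of Vesentini's theorem on the
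subharmonicity of the spectral radius \cite{Ves}.

\bigskip
\noindent{\bf Notation.} The components of $\D D$ are
$\Gamma_0,\dots,\Gamma_J$, with $J\ge1$. We write $d$ for the distance to $\D D$,
$s$ for arclength on $\D D$, and $\tau(s)=|\nabla U|$ for the wall shear. Fix
$d_0>0$ such that $(d,s)$ are smooth coordinates on $\{d<3d_0\}$. There
$U=\tau d+\cO(d^2)$ and $\nabla U=\tau\nabla d+\cO(d)$. Unmarked integrals are over
$D$, $\|\cdot\|$ is the norm of $L^2(D)$, and the dot product involves no complex
conjugation. Constants in $\lesssim$, $\approx$ and $\cO(\cdot)$ depend only on $D$
and $U$. The letter $c$ denotes a small positive constant of this kind.

\section{Strategy of proof}

\subsection{Operators}

Take $(v,w,P)=(\hat v,\hat w,p)(x)e^{\lambda t-i\alpha z}$ with $\alpha>0$, and set
\begin{equation}\label{phys}
\lambda=-i\alpha\gamma-\frac{\alpha^2}R,\qquad \eps=\frac i{\alpha R},\qquad
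\rho=-\alpha^2,\qquad V=-i\alpha\hat v .
\end{equation}
Define $W=U+\gamma$ and the Airy operator $L=W-\eps\Delta$. Incompressibility gives
$\hat w=\alpha^{-2}\dv V$, and \eqref{LNS} becomes
\begin{equation}\label{OS}
LV+\nabla p=0,\qquad L(\dv V)=V\cdot\nabla U+\rho p,\qquad
V=0,\ \ \dv V=0\ \mbox{ on }\D D .
\end{equation}

We study \eqref{OS} for complex parameters with $\I\gamma\ge0$, $\I\eps>0$ and
$\rho\ne0$. Taking imaginary parts shows that $L:H^1_0\to H^{-1}$ is invertible.
Hence \eqref{OS} describes the kernel of
$$
Orr(V,p)=\Big(LV+\nabla p,\ \dv V-L^{-1}(V\cdot\nabla U+\rho p)\Big),
$$
acting from $(H^1_0)^2\times L^2$ to $(H^{-1})^2\times L^2$. This is a compact
perturbation of the Stokes operator. It is therefore Fredholm of index zero, and
it is holomorphic in the parameters. We call $\gamma$ an \emph{eigenvalue} if the
kernel is nontrivial. Nonzero elements of the kernel are smooth, and they have
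$V\neq0$ because $\rho\ne0$.

\subsection{Outline of the construction}

For $\eps=0$, elimination of $V$ gives the Rayleigh equation
\begin{equation}\label{Ray}
\dv\Big(\frac{\nabla p}{W^2}\Big)+\frac{\rho p}{W^2}=0 .
\end{equation}
When $\gamma$ is small, the weight $W^{-2}$ forces $p$ to be close to a constant
$q_j$ on each wall $\Gamma_j$. The bulk of the fluid couples these constants
through a capacity matrix $\sC$, and each wall layer contributes a diagonal term.
The resulting dispersion relation is, approximately,
\begin{equation}\label{disp}
\det\Big(\sC-\frac\rho\gamma(\sA-k\sB)\Big)=0,\qquad k=\eps^{1/2}\gamma^{-3/2},
\end{equation}
where
$$
\sA=\operatorname{diag}\Big(\int_{\Gamma_j}\frac{ds}{\tau}\Big),\qquad
\sB=\operatorname{diag}\big(|\Gamma_j|\big).
$$
The matrix $\sC$ has rank $J$. This is where a hole is needed.

For the physical values \eqref{phys}, the roots of \eqref{disp} lie slightly above
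the negative real axis, so they are formally unstable. But then $W$ almost
vanishes along a curve near each wall. We avoid this critical layer altogether.
Sections \ref{sec-Ray}--\ref{sec-red} justify \eqref{disp} only in a sector where
$\R W\gtrsim|W|$. The roots lie in this sector for suitable complex $\alpha$. In
Section \ref{sec-disp} we show that the smallest argument of an eigenvalue,
suitably measured, is a superharmonic function of $\rho$. If the flow were stable,
the values of this function for $\rho<0$ would be incompatible with those computed
in the sector.

\subsection{Parameters and weights}

Put
$$
\vartheta=\frac{12\pi}{25},\qquad \kappa=|k|,\qquad
\delta=\Big|\frac\eps\gamma\Big|^{1/2}=\kappa|\gamma|,\qquad
\delta_W=\Big|\frac\eps W\Big|^{1/2}.
$$
We call $(\gamma,\eps,\rho)$ \emph{admissible} if
\begin{equation}\label{adm}
0\le\arg\gamma\le\vartheta,\quad \frac\pi2\le\arg\eps\le\frac{4\pi}5,\quad
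|\gamma|\le\gamma_0,\quad\kappa\le\kappa_0,\quad0<|\rho|\le|\gamma|^{1/2}.
\end{equation}
The small constants $\gamma_0,\kappa_0$ depend only on $D$ and $U$, and will be
decreased finitely many times. Admissibility is assumed throughout Sections
\ref{sec-Ray}--\ref{sec-red}. It implies
$$
\R W\approx|W|\approx d+|\gamma|,\qquad \delta_W\le\delta\le\kappa|W|,\qquad
\|W^{-1}\|\lesssim|\gamma|^{-1/2}.
$$
We also fix a real number $a$ with $|\gamma|/2\le a\le2|\gamma|$.

\section{Rayleigh equation}\label{sec-Ray}

This section constructs the slow part of the solution, starting from \eqref{Ray}
with $\gamma=\rho=0$.

\begin{proposition}\label{prop-h}
There are real functions $h_0,\dots,h_J$, smooth in $D$, such that
$\dv(U^{-2}\nabla h_j)=0$, $\sum_jh_j=1$, and
\begin{equation}\label{h-bound}
|\nabla^m(h_j-\delta_{ij})|\lesssim d^{3-m}\quad\mbox{near }\Gamma_i,\qquad0\le m\le3 .
\end{equation}
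The matrix $\sC_{ij}=\int U^{-2}\nabla h_i\cdot\nabla h_j$ is symmetric and
nonnegative, and its kernel is spanned by $(1,\dots,1)$.
\end{proposition}

\begin{proof}
Let $h_j$ be the unique minimizer of $\int U^{-2}|\nabla h|^2$ among $H^1$
functions equal to $\delta_{ij}$ on each $\Gamma_i$. Functions which are locally
constant near $\D D$ show that the minimum is finite. Truncation gives
$0\le h_j\le1$, and uniqueness gives $\sum h_j=1$.

The function $b=U^3(1-TU)$ satisfies
$$
\dv(U^{-2}\nabla b)=3\Delta U-4T(|\nabla U|^2+U\Delta U).
$$
This is negative in a thin collar of $\D D$ if the constant $T$ is large.
Comparison with a multiple of $b$ gives \eqref{h-bound} for $m=0$. Interior
estimates for $\Delta h=2U^{-1}\nabla U\cdot\nabla h$ on discs of radius $d/2$ give
the other cases. The statement on the kernel holds because $D$ is connected.
\end{proof}

For $q\in\CC^{J+1}$ define
$$
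|q|_0=\max_{i,j}|q_i-q_j|,\qquad h^q=\sum_jq_jh_j,\qquad Y=U^{-2}\nabla h^q,\qquad
V^q=-\chi_0(U/a)\,UY,
$$
where $\chi_0$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The
field $Y$ is divergence free, and $|Y|\lesssim|q|_0$.

\begin{lemma}\label{lem-app}
We have $\|V^q/W\|\lesssim|q|_0$ and
\begin{equation}\label{app1}
\Big\|\frac{LV^q+\nabla h^q}W\Big\|+\|\delta_W\dv V^q\|+\|\delta_W^2\nabla\dv V^q\|
\lesssim|\gamma||q|_0 .
\end{equation}
For $\phi\in H^1$,
\begin{equation}\label{app2}
\Big|\int\frac{V^q\cdot\nabla\phi}W+\int Y\cdot\nabla\phi\Big|
\lesssim|\gamma||q|_0\Big\|\frac{\nabla\phi}W\Big\| .
\end{equation}
\end{lemma}

\begin{proof}
The field $V^q$ is supported in $\{d\gtrsim|\gamma|\}$, and
$|\nabla^mV^q|\lesssim|q|_0d^{1-m}$ for $m\le2$. Moreover
$$
LV^q+\nabla h^q=\gamma V^q-\eps\Delta V^q+(1-\chi_0)\nabla h^q .
$$
Since $|\eps|=\kappa^2|\gamma|^3$, the first two claims follow. The last one follows
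from $|1-\chi_0U/W|\lesssim|\gamma/W|$.
\end{proof}

Let $\omega_j$ be the indicator function of
$\{a<\operatorname{dist}(x,\Gamma_j)<2a\}$, normalized to have integral one. Set
$\ell_j(\phi)=\int\omega_j\phi$. By \eqref{h-bound},
\begin{equation}\label{lh}
\ell_j(h_i)=\delta_{ij}+\cO(|\gamma|^3).
\end{equation}

\begin{lemma}\label{lem-Poinc}
If $\phi\in H^1$ and $\ell_j(\phi)=0$ for all $j$, then
$$
\Big\|\frac\phi W\Big\|\lesssim\Big\|\frac{\nabla\phi}W\Big\|,\qquad
\Big|\int\frac{V^q\cdot\nabla\phi}W\Big|\lesssim|\gamma|^{1/2}|q|_0\Big\|\frac{\nabla\phi}W\Big\| .
$$
\end{lemma}

\begin{proof}
On each component of $S=\{d<2a\}$, Poincar\'e's inequality holds with a constant
independent of $a$. Thus
$\|\phi\|_{L^2(S)}\lesssim\|\nabla\phi\|_{L^2(S)}\lesssim|\gamma|\|\nabla\phi/W\|$, and
$$
\|\phi\|^2_{L^2(\D D)}\lesssim a^{-1}\|\phi\|_{L^2(S)}^2+a\|\nabla\phi\|_{L^2(S)}^2
\lesssim|\gamma|\,\|\nabla\phi/W\|^2 .
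$$
Hardy's inequality gives
$\|\phi/W\|\lesssim\|\nabla\phi\|+|\gamma|^{-1/2}\|\phi\|_{L^2(\D D)}$, which proves the
first bound. As $Y$ is bounded and divergence free,
$|\int Y\cdot\nabla\phi|\lesssim|q|_0\|\phi\|_{L^1(\D D)}$. The second bound now follows
from \eqref{app2}.
\end{proof}

\section{Airy equations}\label{sec-Airy}

The Rayleigh equation is obtained by multiplying the second equation of
\eqref{OS} by $W^{-2}$. With viscosity, this multiplier must be corrected so as to
vanish on the wall. We measure the errors with the weight
$$
\varpi=\kappa e^{-cd/\delta}+|\eps||W|^{-3},
$$
which satisfies
\begin{equation}\label{varpi}
\varpi|W|\lesssim\delta,\qquad\|\varpi\|\lesssim\kappa^{3/2}|\gamma|^{1/2}.
\end{equation}

\begin{proposition}\label{prop-Theta}
There is a smooth function $\Theta=W^{-2}+\theta$, holomorphic in $\gamma$ and
vanishing on $\D D$, with the following properties.
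\begin{itemize}
\item[(i)] $|\Theta|\lesssim|W|^{-2}$ and $|\eps\nabla\Theta|\lesssim\delta/|W|$. On
the support of $\omega_j$, $|\Theta|\approx|\gamma|^{-2}$.
\item[(ii)] $L\Theta=W^{-1}+g_0+g_1$, where
$$
|g_0|+|\nabla g_0+\theta\nabla U|\lesssim\varpi/|W|,\qquad|g_1|\lesssim\varpi .
$$
\item[(iii)] With $D_j=\{\operatorname{dist}(x,\Gamma_j)<d_0\}$,
$$
\gamma\int_{D_j}\Theta=\sA_{jj}-k\sB_{jj}+\cO(\kappa^2+|\gamma|^{1/2}).
$$
\end{itemize}
\end{proposition}

\subsection{Slow and fast modes}

Let $W_0=\gamma+\tau d$, and consider on the half line $d\ge0$ the equation
\begin{equation}\label{ODE}
\eps\D_d^3Z=W_0\D_dZ+2\tau Z .
\end{equation}
It has the two solutions
$$
Z_{\rm sl}=\int_0^\infty\xi\,e^{-\xi W_0+\eps\tau^2\xi^3/3}\,d\xi,\qquad
Z_{\rm fa}=\frac{Ai'\big((\eps\tau^2)^{-1/3}W_0\big)}{Ai'\big((\eps\tau^2)^{-1/3}\gamma\big)} .
$$
For $Z_{\rm sl}$, the integral converges since $\R W_0>0$ and $\R\eps\le0$, and
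inserting it in \eqref{ODE} produces the integral of an exact $\xi$-derivative.
For $Z_{\rm fa}$, differentiate the Airy equation $\eps\D_d^2f=W_0f$ twice.

\begin{lemma}\label{lem-y}
The function $y=Z_{\rm sl}-Z_{\rm sl}|_{d=0}\,Z_{\rm fa}-W_0^{-2}$ equals
$-\gamma^{-2}$ at $d=0$. For $m,n\le2$,
\begin{align}
|\D_d^m\D_s^ny|&\lesssim|\gamma|^{-2}\delta^{-m}e^{-cd/\delta}+|\eps||W_0|^{-5-m},\label{y1}\\
\big|y+\gamma^{-2}e^{-d/(k\gamma)}\big|&\lesssim\kappa|\gamma|^{-2}e^{-cd/\delta}+|\eps||W_0|^{-5}.\label{y2}
\end{align}
\end{lemma}

\begin{proof}
The variable $s$ enters only through $\tau$. We have
$W_0^{-2}=\int_0^\infty\xi e^{-\xi W_0}d\xi$, and $|e^\sigma-1|\le|\sigma|$ when
$\R\sigma\le0$. Differentiation under the integral therefore gives
$$
|\D_d^m\D_\tau^n(Z_{\rm sl}-W_0^{-2})|\lesssim|\eps||W_0|^{-5-m}.
$$
In particular $Z_{\rm sl}|_{d=0}=\gamma^{-2}(1+\cO(\kappa^2))$.

The arguments of $Ai'$ lie in the sector $|\arg X|<\pi/3$ and have modulus
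$\gtrsim\kappa^{-2/3}$. In this sector the classical expansion
$$
Ai'(X)=-\frac{X^{1/4}}{2\sqrt\pi}e^{-\frac23X^{3/2}}\big(1+\cO(|X|^{-3/2})\big)
$$
holds and may be differentiated \cite{Olver}. It yields
$$
Z_{\rm fa}=\Big(\frac{W_0}\gamma\Big)^{1/4}e^{-S}\big(1+\cO(\kappa)\big),\qquad
S=\int_0^d\Big(\frac{\gamma+\tau d'}\eps\Big)^{1/2}dd' .
$$
The integrand has its argument in $[-2\pi/5,0]$. Hence
$\R S\gtrsim|S|\gtrsim d/\delta$ and $|\D_\tau^nS|\lesssim|S|$. Also
$|W_0/\gamma|\lesssim1+\kappa d/\delta$ and $S=d/(k\gamma)+\cO(\kappa d^2/\delta^2)$.
It follows that
$$
|\D_d^m\D_\tau^nZ_{\rm fa}|\lesssim\delta^{-m}e^{-cd/\delta},\qquad
Z_{\rm fa}=e^{-d/(k\gamma)}+\cO(\kappa e^{-cd/\delta}),
$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Theta}]
Let $\chi(d)$ be a cutoff equal to $1$ for $d\le d_0$ and to $0$ for $d\ge2d_0$. Take
$\theta=\chi y$. Then $\Theta$ vanishes on $\D D$, and (i) follows from \eqref{y1}.

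Set $G=W_0y-\eps\D_d^2(y+W_0^{-2})$. Since $y+W_0^{-2}$ solves \eqref{ODE}, we have
$$
\D_dG+\tau y=0 .
$$
Thus $G=\tau\int_d^\infty y$, and \eqref{y1} gives
$|G|+|\D_sG|+d|y|\lesssim\varpi/|W|$ for $d\le 2d_0$, after decreasing $c$. Put
$g_0=\chi G$. The leading normal terms in $\nabla g_0+\theta\nabla U$ cancel, and what
remains is $\cO(|G|+|\D_sG|+d|y|)$. Next,
$$
g_1=\chi(W-W_0)y-\eps\big(\Delta(\chi y)-\chi\D_d^2y\big)
-\eps\big(\Delta W^{-2}-\chi\D_d^2W_0^{-2}\big).
$$
The first term is $\cO(d^2|y|)$. The second is
$\eps\,\cO(|y|+|\D_dy|+|\D_sy|+|\D_s^2y|)$. The third is $\cO(|\eps||W|^{-3})$,
because $\Delta W^{-2}=6|\nabla U|^2W^{-4}-2W^{-3}\Delta U$. Each of them is
$\cO(\varpi)$, which proves (ii).

Finally, $W^{-2}-W_0^{-2}=\cO(d^2|W|^{-3})$ and the area element is
$(1+\cO(d))\,dd\,ds$. Hence
$\int_{D_j}W^{-2}=\sA_{jj}/\gamma+\cO(|\log|\gamma||)$. By \eqref{y2},
$\gamma\int_{D_j}y=-k\sB_{jj}+\cO(\kappa^2)$. This proves (iii).
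\end{proof}

\subsection{The viscous Rayleigh identity}

\begin{lemma}\label{lem-id}
Let $V\in H^1_0$ and $f=\dv V\in H^1_0$ satisfy $Lf=V\cdot\nabla U+Q$ with
$Q\in L^2$. Put $\cN=\|V/W\|+\|Q/W\|$. Then
\begin{equation}\label{f-est}
\|f\|+\|\delta_W\nabla f\|\lesssim\cN .
\end{equation}
Moreover, for every $\phi\in H^1$,
\begin{equation}\label{id}
\int\frac{V\cdot\nabla\phi}W+\int Q\phi\Theta=Err(\phi),\qquad
|Err(\phi)|\lesssim\cN\Big(\|\varpi\phi\|+\delta\Big\|\frac{\nabla\phi}W\Big\|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Multiply the equation by $e^{-2i\pi/5}\bar f/|W|$, integrate, and take the real
part. The arguments of $W$ and $\eps$ lie in $[0,4\pi/5]$, so the main terms control
$\|f\|^2+\|\delta_W\nabla f\|^2$. The term in which a derivative falls on $|W|^{-1}$
is $\cO(\kappa\|f\|\|\delta_W\nabla f\|)$. This gives \eqref{f-est}.

Both $f$ and $\Theta$ vanish on $\D D$, so
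$$
\int(Lf)\phi\Theta=\int f\phi\,L\Theta+\eps\int(\Theta\nabla f-f\nabla\Theta)\cdot\nabla\phi .
$$
Insert $L\Theta=W^{-1}+g_0+g_1$, and integrate $f=\dv V$ by parts against
$\phi(W^{-1}+g_0)$. The terms containing $\phi W^{-2}V\cdot\nabla U$ cancel, and we
obtain the identity in \eqref{id} with
\begin{align*}
Err(\phi)={}&-\int g_0V\cdot\nabla\phi-\int\phi\,V\cdot(\nabla g_0+\theta\nabla U)
+\int f\phi g_1\\
&+\eps\int(\Theta\nabla f-f\nabla\Theta)\cdot\nabla\phi .
\end{align*}
The bound follows from Proposition \ref{prop-Theta}, \eqref{varpi} and
\eqref{f-est}.
\end{proof}

\section{Pressure and dissipation}\label{sec-Stokes}

For complex wavenumbers, the viscous term in our energy estimate has no useful
sign. We show here that it is small.

\begin{proposition}\label{prop-Stokes}
For $V\in H^2\cap H^1_0$ and $p\in H^1$, set
$$
\cG=\Big\|\frac{LV+\nabla p}W\Big\|+\|\delta_W\dv V\|+\|\delta_W^2\nabla\dv V\| .
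$$
Then
\begin{equation}\label{St1}
\|\delta_W\nabla V\|+\|\nabla p/W\|\lesssim\|V\|+\cG .
\end{equation}
Moreover, for every $\eta>0$ there are $C_\eta$ and $\kappa_\eta>0$ such that, if
$\kappa\le\kappa_\eta$,
\begin{equation}\label{St2}
\|\delta_W\nabla V\|\le\eta\|V\|+C_\eta\cG .
\end{equation}
\end{proposition}

We use the standard local estimate for the Stokes system
\cite[Chapter IV]{Galdi}, \cite{GM}. Let $\Omega$ be the unit disc $B_1$, or its part
on one side of a curve through the center which is $C^3$-close to a diameter. If
$-\Delta V+\nabla\pi=F$ in $\Omega$, and $V=0$ on the curve, then
\begin{equation}\label{local}
\|V\|_{H^2(\Omega\cap B_{1/2})}+\|\nabla\pi\|_{L^2(\Omega\cap B_{1/2})}
\lesssim\|V\|_{L^2(\Omega)}+\|F\|_{L^2(\Omega)}+\|\dv V\|_{H^1(\Omega)} .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-Stokes}]
Let $T\ge1$, with $T\kappa$ small. On a disc of radius comparable to $T\delta_W$, the
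function $W$ varies by a factor $1+\cO(T\kappa)$. We can therefore choose a family
of such discs $B$, each contained in $D$ or centered on $\D D$, such that the
concentric discs $\frac14B$ cover $D$ and the overlap is bounded independently of
$T$. A subscript $B$ will indicate that norms are taken on $B\cap D$.

Take first $T=1$. Rescale each disc to unit size and apply \eqref{local} to
$-\eps\Delta V+\nabla p=(LV+\nabla p)-WV$. This gives \eqref{St1} with
$\frac12B$ on the left and $B$ on the right. Summation proves \eqref{St1}.

For \eqref{St2}, it suffices to find $T$, $\kappa_\eta$ and $C_\eta$ such that each
disc satisfies
$$
\|\delta_W\nabla V\|_{\frac14B}\le\eta\|V\|_B+C_\eta\cG_B .
$$
Suppose that this is impossible. For every large $n$ there is then a
counterexample with $T=n$, $\kappa\le n^{-2}$ and $C_\eta=n^2$. Rescale its disc to
$B_1$, divide the equation by the value of $W$ at the center, and normalize. We
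obtain domains $\Omega_n$, converging along a subsequence to a disc or a half disc
$\Omega$, and functions satisfying
$$
V_n-\eps_n\Delta V_n+\nabla p_n=o(1),\qquad\dv V_n=o(1)\qquad\mbox{in }L^2(\Omega_n),
$$
$$
\|V_n\|_{L^2(\Omega_n)}\lesssim\eta^{-1},\qquad
|\eps_n|\int_{\Omega_n\cap B_{1/4}}|\nabla V_n|^2=1 .
$$
Here $|\eps_n|\approx n^{-2}$ and $\pi/2-\vartheta\le\arg\eps_n\le4\pi/5$. In
particular $\I\eps_n\gtrsim|\eps_n|$.

By the local form of \eqref{St1}, $\nabla p_n$ and $|\eps_n|^{1/2}\nabla V_n$ are
bounded in $L^2(\Omega_n\cap B_{1/2})$. Extend $V_n$ by zero. Subtract a constant
from $p_n$ and extend it to a bounded sequence in $H^1(B_{1/2})$. Along a
subsequence, $V_n\rightharpoonup V_*$ and $p_n\to p_*$ in $L^2(B_{1/2})$, with
$p_*\in H^1$. The limit satisfies $\dv V_*=0$ in $B_{1/2}$, $V_*=-\nabla p_*$ in
$\Omega\cap B_{1/2}$, and $V_*=0$ outside $\Omega$.

Let $\chi\ge0$ be a cutoff supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$.
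Testing the equation with $\chi\bar V_n$ gives
$$
\int\chi|V_n|^2+\eps_n\int\chi|\nabla V_n|^2=\int p_n\bar V_n\cdot\nabla\chi+o(1).
$$
The right side converges to $\int p_*\bar V_*\cdot\nabla\chi=\int\chi|V_*|^2$, which
is real. Taking imaginary parts, we find $|\eps_n|\int\chi|\nabla V_n|^2\to0$. This
contradicts the normalization.
\end{proof}

\section{Reduction to the wall pressures}\label{sec-red}

We can now give \eqref{disp} a precise meaning. Write $t=\rho/\gamma$ and
$$
M=|q|_0+|t||q| .
$$

\begin{proposition}\label{prop-E}
For admissible parameters there is a square matrix $\sE$ of size $J+1$ which is
singular if and only if $\gamma$ is an eigenvalue, and which satisfies
\begin{equation}\label{E-est}
\big|\sE q-\big(\sC-t(\sA-k\sB)\big)q\big|\lesssim\big(\kappa^{3/2}+|\gamma|^{1/2}\big)M
\end{equation}
for all $q\in\CC^{J+1}$. For fixed $a,\eps,\rho$, it is holomorphic in $\gamma$.
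\end{proposition}

Given $q$, we look for $V\in H^1_0$, $p\in L^2$ and $\mu\in\CC^{J+1}$, with
$\dv V\in H^1_0$, such that
\begin{equation}\label{Grushin}
\begin{gathered}
LV+\nabla p=0,\qquad L(\dv V)=V\cdot\nabla U+Q,\qquad
Q=\rho p+\sum_j\mu_j\frac{\omega_j}\Theta,\\
\ell_j(p-h^q)=0\qquad(0\le j\le J).
\end{gathered}
\end{equation}
Any solution has $V\in H^2$ and $p\in H^1$. Put
$$
\tilde V=V-V^q,\qquad\tilde p=p-h^q,\qquad X=\|\tilde V\|+\|\nabla\tilde p/W\|,
$$
and let $\cN$ be as in Lemma \ref{lem-id}.

\begin{lemma}\label{lem-key}
Every solution of \eqref{Grushin} satisfies
$$
X\lesssim|\gamma|^{1/2}M,\qquad\cN\lesssim|\gamma|^{-1/2}M,\qquad|\mu|\lesssim M .
$$
\end{lemma}

\begin{proof}
{\bf Bounds for the sources.} By Lemma \ref{lem-Poinc},
$\|\tilde p/W\|\lesssim X$. Hence
\begin{equation}\label{rhop}
|\rho|\,\|p/W\|\lesssim|\gamma|^{1/2}M+|\rho|X .
\end{equation}
Since $\|\omega_j/(\Theta W)\|\lesssim|\gamma|^{1/2}$, it follows that
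$\cN\lesssim M+|\gamma|^{-1}X+|\gamma|^{1/2}|\mu|$. Taking $\phi=h_i$ in \eqref{id}
gives
\begin{equation}\label{mu}
\sum_j\mu_j\ell_j(h_i)=-\int\frac{V\cdot\nabla h_i}W-\rho\int ph_i\Theta+Err(h_i).
\end{equation}
We have $\|\nabla h_i/W\|\lesssim1$. Thus \eqref{varpi} gives
\begin{equation}\label{Errh}
|Err(h_i)|\lesssim\big(\kappa^{3/2}|\gamma|^{1/2}+\kappa|\gamma|\big)\cN .
\end{equation}
From \eqref{lh}, \eqref{rhop} and $|\rho|\le|\gamma|^{1/2}$ we deduce
$|\mu|\lesssim M+X+\kappa|\gamma|^{1/2}\cN$. Therefore
\begin{equation}\label{muN}
|\mu|\lesssim M+|\gamma|^{-1/2}X,\qquad\cN\lesssim M+|\gamma|^{-1}X .
\end{equation}

{\bf Pressure and dissipation.} The pair $(\tilde V,\tilde p)$ solves
\begin{equation}\label{tilde}
L\tilde V+\nabla\tilde p=-(LV^q+\nabla h^q).
\end{equation}
By \eqref{app1}, \eqref{f-est} and \eqref{muN}, the corresponding quantity $\cG$
satisfies
$$
\cG\lesssim|\gamma|M+\delta\cN\lesssim|\gamma|M+\kappa X .
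$$
For small $\kappa$, Proposition \ref{prop-Stokes} thus yields
\begin{equation}\label{XV}
X\lesssim\|\tilde V\|+|\gamma|M,\qquad
\|\delta_W\nabla\tilde V\|\lesssim\eta X+C_\eta(\kappa X+|\gamma|M).
\end{equation}

{\bf Energy estimate.} Multiply \eqref{tilde} by the complex conjugate of
$\tilde V/W$ and integrate. The main term is $\int(W/\overline W)|\tilde V|^2$. The
argument of $W/\overline W$ lies in $[0,2\vartheta]$, so this term has modulus at
least $\cos\vartheta\,\|\tilde V\|^2$. The viscous term is
$\cO(\|\delta_W\nabla\tilde V\|^2+\kappa X\|\delta_W\nabla\tilde V\|)$. The right side
contributes $\cO(|\gamma|MX)$.

The pressure term is the conjugate of $\int\tilde V\cdot\nabla\phi/W$, where $\phi$ is
the conjugate of $\tilde p$. The weights $\omega_j$ are real, so $\ell_j(\phi)=0$, and
$\mu$ does not appear in \eqref{id}. We also have
$\|\varpi\phi\|\lesssim\delta\|\phi/W\|\lesssim\delta X$. Using \eqref{id} for $V$ and
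Lemma \ref{lem-Poinc} for $V^q$, we get
\begin{align*}
\Big|\int\frac{\tilde V\cdot\nabla\phi}W\Big|
&\lesssim|\rho|\,\|p/W\|X+\delta\cN X+|\gamma|^{1/2}MX\\
&\lesssim|\gamma|^{1/2}MX+(|\rho|+\kappa)X^2 .
\end{align*}
Together with \eqref{XV}, these bounds give, with a new constant $C_\eta$,
$$
X^2\lesssim\big(\eta^2+C_\eta\kappa+|\gamma|^{1/2}\big)X^2+|\gamma|^{1/2}MX
+C_\eta|\gamma|^2M^2 .
$$
Choose first $\eta$, and then $\kappa_0$ and $\gamma_0$, small enough to absorb the
first term on the right. This proves $X\lesssim|\gamma|^{1/2}M$. The other two
bounds follow from \eqref{muN}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-E}]
Problem \eqref{Grushin} is obtained from $Orr$ by adding $J+1$ unknowns and $J+1$
equations, so it has index zero. By Lemma \ref{lem-key} with $q=0$, it is
injective. It therefore has a unique solution, which is linear in $q$ and
holomorphic in $\gamma$. Define $(\sE q)_i$ as the left side of \eqref{mu}.

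By \eqref{lh}, $\sE q=0$ is equivalent to $\mu=0$. Also by \eqref{lh}, every $p$
satisfies the last line of \eqref{Grushin} for exactly one $q$. Hence $\sE$ is
singular exactly when \eqref{OS} has a nonzero solution.

It remains to evaluate the right side of \eqref{mu}. By \eqref{app2} and Lemma
\ref{lem-key},
$$
-\int\frac{V\cdot\nabla h_i}W=\int Y\cdot\nabla h_i+\cO(|\gamma|M+X)
=(\sC q)_i+\cO(|\gamma|^{1/2}M).
$$
Next, $|\rho\int\tilde ph_i\Theta|\lesssim|\rho||\gamma|^{-1/2}X\lesssim|\gamma|^{1/2}M$.
On $D_j$ we have $h^qh_i=q_i\delta_{ij}+\cO(d^3|q|)$. Since
$|\rho||q|\le|\gamma|M$, Proposition \ref{prop-Theta} gives
$$
\rho\int h^qh_i\Theta=\rho q_i\int_{D_i}\Theta+\cO(|\rho||q|)
=t(\sA_{ii}-k\sB_{ii})q_i+\cO\big((\kappa^2+|\gamma|^{1/2})M\big).
$$
Finally, \eqref{Errh} and Lemma \ref{lem-key} give
$|Err(h_i)|\lesssim(\kappa^{3/2}+|\gamma|^{1/2})M$. This proves \eqref{E-est}.
\end{proof}

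\section{Study of the dispersion relation}\label{sec-disp}

\subsection{Location of the roots}

Let $\tilde\sC=\sA^{-1/2}\sC\sA^{-1/2}$. This symmetric matrix has rank $J\ge1$. Denote
its distinct positive eigenvalues by $\nu_1<\nu_2<\cdots$. Let $\sB_j$ be the
compression of $\sA^{-1}\sB$ to $\ker(\tilde\sC-\nu_j)$. Each $\sB_j$ is symmetric and
positive definite.

\begin{lemma}\label{lem-rough}
If the parameters are admissible and $\gamma$ is an eigenvalue, then for some $j$
\begin{equation}\label{rough}
\frac\rho\gamma=\nu_j\big(1+\cO(\kappa+|\gamma|^{1/2})\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sE q=0$ with $q\ne0$, and put $\tilde q=\sA^{1/2}q$. Since
$|q|_0\lesssim|\tilde\sC\tilde q|$, we have
$M\lesssim|(\tilde\sC-t)\tilde q|+|t||\tilde q|$. By \eqref{E-est},
$$
|(\tilde\sC-t)\tilde q|\lesssim(\kappa+|\gamma|^{1/2})|t||\tilde q| .
$$
The distance from $t$ to the spectrum of $\tilde\sC$ is thus a small multiple of
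$|t|$. As $t\ne0$, the nearest point of the spectrum is not $0$.
\end{proof}

We fix $\kappa_0$ and $\gamma_0$ for good, so that the relative error in \eqref{rough}
is at most $1/100$.

\subsection{Complex wavenumbers}

We now keep $R$ fixed and continue the relations \eqref{phys} in the wavenumber.
Set
\begin{equation}\label{family}
\rho_*=R^{-2/7},\qquad\rho=\rho_*\zeta,\qquad\eps=-\rho_*^3\zeta^{-1/2},
\end{equation}
for $\zeta$ in the region
$$
\cS=\{\zeta=re^{i\psi}:\ r_0\le r\le r_1,\ \psi_1\le\psi\le\pi\},\qquad
\psi_1=\frac{4\pi}9 .
$$
The radii $1\le r_0<r_1$ will be chosen independently of $R$, and $R$ is always
taken large in terms of $r_1$. On $\cS$ we have
$\arg\eps=\pi-\psi/2\in[\pi/2,7\pi/9]$. The side $\psi=\pi$ corresponds to
\eqref{phys} with the real wavenumber $\alpha=(\rho_*r)^{1/2}$.

Let $K=2\kappa_0^{-2/3}$, $\gamma_1=\gamma_0/2$, and
$$
\Sigma=\{\gamma:\ 0\le\arg\gamma\le\vartheta,\ \ K\rho_*/2\le|\gamma|\le2\gamma_1\}.
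$$
For $\zeta\in\cS$ and $\gamma\in\Sigma$, the parameters are admissible. By Lemma
\ref{lem-rough}, an eigenvalue in $\Sigma$ has $|\arg\gamma-\psi|\le1/50$. Consequently:
\begin{itemize}
\item[(a)] for $\zeta\in\cS$, the segment $[K\rho_*,\gamma_1]$ contains no eigenvalue;
\item[(b)] for $\psi=\pi$, the set $\Sigma$ contains no eigenvalue.
\end{itemize}
Fix also $\psi_2=5\pi/11$, so that $\psi_1<\psi_2<\vartheta$.

\begin{lemma}\label{lem-branch}
Let $r_0$ be large, and let $\zeta\in\cS$ with $\psi\le\psi_2$. Every eigenvalue in
$\Sigma$ has the form
\begin{equation}\label{branch}
\gamma=\frac\rho{\nu_j}\Big(1-\beta k_j+\cO(r^{-21/8})\Big),\qquad
k_j=i\nu_j^{3/2}\zeta^{-7/4},
\end{equation}
where $\beta$ is an eigenvalue of $\sB_j$. Conversely, every such pair $(j,\beta)$
gives an eigenvalue of this form in $\Sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-rough}, eigenvalues in $\Sigma$ have $|\gamma|\approx|\rho|$. For such
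$\gamma$ we have $\kappa\approx r^{-7/4}$, and $|\gamma|^{1/2}\le\kappa^{3/2}$ once $R$
is large. So it is enough to examine the discs $|t/\nu_j-1|\le Cr^{-7/4}$, with $C$
a large constant. For large $r_0$, the corresponding values of $\gamma$ lie in the
interior of $\Sigma$.

On such a disc take $a=|\rho|/\nu_j$, so that $\sE$ is holomorphic in $t$. There
$k=k_j+\cO(\kappa^2)$, and \eqref{E-est} gives
$$
\sA^{-1/2}\sE\sA^{-1/2}=\tilde\sC-t+\nu_jk_j\sA^{-1}\sB+\cO(\kappa^{3/2}).
$$
The block on the orthogonal complement of $\ker(\tilde\sC-\nu_j)$ has a bounded
inverse, and the off-diagonal blocks are $\cO(\kappa)$. The Schur complement is
therefore
$$
\nu_j-t+\nu_jk_j\sB_j+\cO(\kappa^{3/2}).
$$
Since $\sB_j$ is symmetric, this matrix is invertible outside disjoint discs of
radius $\cO(r^{-21/8})$ centered at the points $t=\nu_j(1+\beta k_j)$. The same is
true if the error term is multiplied by any number in $[0,1]$. By the argument
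principle, the determinant vanishes in each of these discs. Since $\gamma=\rho/t$,
the lemma follows.
\end{proof}

\subsection{A superharmonic function}

For $\I\gamma\ge0$ with $\gamma\ne K\rho_*,\gamma_1$, define
$$
\Phi(\gamma)=\arg\frac{\gamma-K\rho_*}{\gamma_1-\gamma}\in[0,\pi].
$$
This function is harmonic in the upper half plane. For $0<\sigma<\pi$, the closure
of $\{\Phi\le\sigma\}$ is the compact region bounded by the segment
$[K\rho_*,\gamma_1]$ and a circular arc meeting it at the angle $\sigma$. For
$\sigma=\vartheta$, this region is contained in $\Sigma$. We set
$$
\Psi(\zeta)=\inf\{\Phi(\gamma):\ \gamma\mbox{ is an eigenvalue},\ \I\gamma\ge0\},
$$
with $\Psi(\zeta)=\pi$ if there is no such eigenvalue.

\begin{lemma}\label{lem-super}
The function $\Psi$ is lower semicontinuous on $\cS$ and superharmonic in its
interior.
\end{lemma}

\begin{proof}
The set of pairs $(\gamma,\zeta)$ for which $Orr$ is not invertible is closed. By
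(a), it avoids the segment $[K\rho_*,\gamma_1]$. The compactness of the regions just
described gives lower semicontinuity. It also shows that, when $\Psi(\zeta_*)<\pi$,
the infimum is attained at some $\gamma_*$ with $\I\gamma_*>0$.

Let $\zeta_*$ be an interior point. If $\Psi(\zeta_*)=\pi$, the mean value inequality
at $\zeta_*$ is trivial. Otherwise we use analytic Fredholm theory. By (a), the
eigenvalues at $\zeta_*$ are isolated in $\{\I\gamma>0\}$. Near $(\gamma_*,\zeta_*)$,
the eigenvalues are the zeros of a holomorphic function of $(\gamma,\zeta)$. Let
$\gamma^{(1)}(\zeta),\dots,\gamma^{(n)}(\zeta)$ be those near $\gamma_*$, counted with
multiplicity. The residue theorem shows that
$\frac1n\sum_i\Phi(\gamma^{(i)}(\zeta))$ is harmonic in $\zeta$. This function
dominates $\Psi$ and agrees with it at $\zeta_*$. Hence $\Psi(\zeta_*)$ is at least
the mean of $\Psi$ over every small circle centered at $\zeta_*$.
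\end{proof}

Let $\beta_1>0$ be the smallest eigenvalue of $\sB_1$, and put $b=\beta_1\nu_1^{3/2}$.
We compare $\Psi$ with the harmonic function
$$
H(\zeta)=\arg(\zeta-K\nu_1)-b\,r^{-7/4}\cos\frac{7\psi}4 .
$$

\begin{lemma}\label{lem-PsiH}
For large $r_0$, and for $\zeta\in\cS$ with $\psi\le\psi_2$, we have
$|\Psi(\zeta)-H(\zeta)|\lesssim r^{-21/8}$.
\end{lemma}

\begin{proof}
For the eigenvalue \eqref{branch},
$\Phi(\gamma)=\arg(\gamma-K\rho_*)+\cO(\rho_*r)$. For large $R$, this gives
$$
\Phi(\gamma)=\arg(\zeta-K\nu_j)-\beta\nu_j^{3/2}r^{-7/4}\cos\frac{7\psi}4+\cO(r^{-21/8}).
$$
These values are smaller than $\vartheta$ if $r_0$ is large, whereas eigenvalues
outside $\Sigma$ have $\Phi>\vartheta$. So $\Psi$ is the smallest of them. For $j>1$,
$$
\arg(\zeta-K\nu_j)-\arg(\zeta-K\nu_1)\gtrsim r^{-1},
$$
so the minimum occurs for $j=1$. Since $\cos(7\psi/4)<0$ on $[\psi_1,\psi_2]$, it
occurs for $\beta=\beta_1$, up to the stated error.
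\end{proof}

\subsection{Instability at real wavenumbers}

\begin{proof}[Proof of Theorem \ref{theo-main}]
Fix $r_0$ as in Lemma \ref{lem-PsiH}. We claim that, if $r_1$ is large enough, then
for every large $R$ there is $r\in[r_0,r_1]$ such that
\begin{equation}\label{claim}
\Psi(-r)<\pi-\frac b5\,r^{-7/4}.
\end{equation}
Suppose that there is no such $r$. Since $H(-r)=\pi-br^{-7/4}/\sqrt2$, we then have
$\Psi-H\ge\frac b2r^{-7/4}$ on the side $\psi=\pi$ of $\cS$.

The opening of $\cS$ is $5\pi/9$. Take $m=16/9$, so that $7/4<m<9/5$. The function
$\cos m(\psi-\psi_0)$, with $\psi_0=(\psi_1+\pi)/2$, then has a positive lower bound on
$[\psi_1,\pi]$. Consider the harmonic function
$$
\mathcal B(\zeta)=\frac b2\,r^{-7/4}\sin\frac{7(\psi-\psi_1)}4
-C_1\Big[\Big(\frac{r_0}r\Big)^m+\Big(\frac r{r_1}\Big)^m\Big]\cos m(\psi-\psi_0).
$$
For a large constant $C_1$, independent of $r_1$ and $R$, we have
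$\Psi-H\ge\mathcal B$ on $\D\cS$. On the side $\psi=\pi$ this is our assumption. On
the side $\psi=\psi_1$ it follows from Lemma \ref{lem-PsiH}, since $m<21/8$. On the
two arcs it holds because $\Psi$ and $H$ are bounded.

By Lemma \ref{lem-super} and the minimum principle, $\Psi-H\ge\mathcal B$ throughout
$\cS$. On the ray $\psi=\psi_2$, Lemma \ref{lem-PsiH} therefore gives
$$
\frac b2\,r^{-7/4}\sin\frac{7(\psi_2-\psi_1)}4
\le Cr^{-21/8}+C_1\Big(\frac{r_0}r\Big)^m+C_1\Big(\frac r{r_1}\Big)^m .
$$
Choose $r$ so large that the first two terms on the right add up to less than half
of the left side. Then choose $r_1>r$ so large that the third term is less than
the other half. Neither choice depends on $R$. This contradiction proves
\eqref{claim}.

From now on $r_1$ is fixed, and constants may depend on it. By \eqref{claim}, for
each large $R$ there are $\zeta=-r$ and an eigenvalue $\gamma$ with $\I\gamma\ge0$ and
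$\Phi(\gamma)\le\pi-\frac b5r_1^{-7/4}$. By (b), $\gamma\notin\Sigma$. Hence
$$
\Phi(\gamma)>\vartheta,\qquad|\gamma-K\rho_*|\ge\frac{K\rho_*}2,\qquad
|\gamma_1-\gamma|\ge\frac{\gamma_1}2 .
$$
It follows that
$$
\I\gamma=\frac{|\gamma-K\rho_*|\,|\gamma_1-\gamma|}{\gamma_1-K\rho_*}\,\sin\Phi(\gamma)
\gtrsim\rho_* .
$$
The wavenumber $\alpha=(\rho_*r)^{1/2}$ is real and comparable to $R^{-1/7}$. The
eigenfunction gives a smooth nonzero solution of \eqref{LNS} through \eqref{phys},
and its growth rate is
$$
\R\lambda=\alpha\I\gamma-\frac{\alpha^2}R\gtrsim R^{-3/7}.
$$
This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, Linear stability of pipe Poiseuille
flow at high Reynolds number regime, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{CWuZ} Q. Chen, D. Wu and Z. Zhang, Tollmien--Schlichting waves near
neutral stable curve, arXiv:2502.02258.

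\bibitem{DMS} K. Deguchi, H. Munawar and R. Song, Analysis of inviscid shear
instability of axisymmetric flows, arXiv:2601.18029.

\bibitem{DR} P. G. Drazin and W. H. Reid, \emph{Hydrodynamic Stability}, 2nd ed.,
Cambridge University Press, 2004.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of
the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GM} M. Giaquinta and G. Modica, Non linear systems of the type of the
stationary Navier--Stokes system, \emph{J. Reine Angew. Math.} 330 (1982).

\bibitem{GGN} E. Grenier, Y. Guo and T. T. Nguyen, Spectral instability of
characteristic boundary layer flows, \emph{Duke Math. J.} 165 (2016).

\bibitem{GGNc} E. Grenier, Y. Guo and T. T. Nguyen, Spectral instability of
general symmetric shear flows in a two-dimensional channel, \emph{Adv. Math.} 292
(2016).

\bibitem{HS} P. Hall and F. T. Smith, On strongly nonlinear vortex/wave
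interactions in boundary-layer transition, \emph{J. Fluid Mech.} 227 (1991).

\bibitem{Heaton} C. J. Heaton, Linear instability of annular Poiseuille flow,
\emph{J. Fluid Mech.} 610 (2008).

\bibitem{Hocking} L. M. Hocking, Long wavelength disturbances to non-planar
parallel flow, \emph{J. Fluid Mech.} 31 (1968).

\bibitem{Howard} L. N. Howard, Note on a paper of John W. Miles, \emph{J. Fluid
Mech.} 10 (1961).

\bibitem{KD} R. R. Kerswell and A. Davey, On the linear instability of elliptic
pipe flow, \emph{J. Fluid Mech.} 316 (1996).

\bibitem{LWZ} H. Li, Y. Wang and Z. Zhang, Neutral curves and traveling waves in
plane Poiseuille flow, arXiv:2607.21265.

\bibitem{MWNT} E. Merzari, S. Wang, H. Ninokata and V. Theofilis, Biglobal linear
stability analysis for the flow in eccentric annular channels and a related
geometry, \emph{Phys. Fluids} 20 (2008).

\bibitem{MJ} J. E. Mott and D. D. Joseph, Stability of parallel flow between
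concentric cylinders, \emph{Phys. Fluids} 11 (1968).

\bibitem{Olver} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic
Press, 1974.

\bibitem{SZ} J. Sj\"ostrand and M. Zworski, Elementary linear algebra for advanced
spectral problems, \emph{Ann. Inst. Fourier} 57 (2007).

\bibitem{Smith} F. T. Smith, Instability of flow through pipes of general
cross-section, Parts 1 and 2, \emph{Mathematika} 26 (1979).

\bibitem{TY} T. Tatsumi and T. Yoshimura, Stability of the laminar flow in a
rectangular duct, \emph{J. Fluid Mech.} 212 (1990).

\bibitem{Ves} E. Vesentini, On the subharmonicity of the spectral radius,
\emph{Boll. Un. Mat. Ital.} (4) 1 (1968).

\bibitem{Yud} V. I. Yudovich, \emph{The Linearization Method in Hydrodynamical
Stability Theory}, Transl. Math. Monogr. 74, Amer. Math. Soc., 1989.

\end{thebibliography}

\end{document}
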